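\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\orb}{\chi_{\mathrm{orb}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tC}{\widetilde{C}}

\begin{document}
\begin{center}
{\bf {\LARGE Finiteness of singularities of projective symplectic fourfolds}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\begin{abstract}
We prove that only finitely many analytic types of singularities occur on four-dimensional projective symplectic varieties. Nothing is assumed about the deformation type, the second Betti number or the existence of a symplectic resolution. The result is deduced from the terminal case, where we also bound the number of singular points.
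\end{abstract}

\section{Introduction}\label{1}

There are infinitely many ADE-singularities, but only those of rank at most 19 can lie on a projective symplectic surface. In dimension four, Yamagishi \cite{Y} determined the singularities of the Fano variety of lines on a cubic fourfold with simple singularities and no plane. More generally, he treated the varieties having a unique symplectic resolution which is of $K3^{[2]}$-type. His argument uses moduli of objects on $K3$ surfaces, and so it is tied to this deformation type. The question behind it is which singularities a projective symplectic fourfold can have at all.

Four-dimensional symplectic singularities are not classified, even when they are isolated. Besides the quotient singularities there are infinitely many toric hyperk\"ahler cones (see \cite[Ch.~13]{BG}) and the infinite series of \cite{BBFJLS}. Projective symplectic fourfolds are not classified either. In this article we show that, all the same, only finitely many singularities occur on them (Theorem \ref{main1}).

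The closest earlier result is that of Fu and Menet \cite{FM}. Extending the work of Guan \cite{G}, they bound the Betti numbers, the number of singular points and the local groups of primitive symplectic fourfolds with isolated \emph{quotient} singularities. They use the relation of Libgober--Wood and Salamon \cite{LW}, \cite{Sa} among Hodge numbers, and determine the sign of its local correction terms from the list of possible groups. In another direction, Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} show that primitive symplectic varieties of given dimension with a Lagrangian fibration form finitely many deformation classes. Together with the SYZ conjecture for singular varieties, this bounds the singularities when $b_2\ge5$. That route cannot reach $b_2=3$, where there are no fibrations and no non-trivial polarized locally trivial deformations.

We first treat terminal fourfolds (Theorem \ref{main2}). By the work of Namikawa--Odaka \cite{NO}, Xu--Zhuang \cite{XZ} and Odaka \cite{O}, each singular point is then a hyperk\"ahler cone built on a self-dual Einstein 4-orbifold $M$. We follow the strategy of \cite{G} and \cite{FM}, but we have no list of singularities. We can show only that the correction term is positive up to an error controlled by the orbifold Euler number of $M$.

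To bound this error we use a second global relation. On a hyperk\"ahler manifold, the supertrace of the heat kernel of the Dirac operator is non-negative at every point and at every time. Indeed, it is an integral of $\det(1-g)$ over holonomies $g$ of Brownian loops. It follows that each singular point takes up a positive share $\kappa$ of $\chi(\cO)=3$, and we prove that $\kappa$ controls the Euler number of $M$. Finally we pass from the terminal case to the general one by following chains of $\C^*$-invariant curves in a terminalization.

The proof does not give an explicit list of the singularities, and several steps are special to dimension four.

\section{Generalities on symplectic fourfolds}\label{2}

We work over $\C$. A \emph{symplectic variety} is a normal variety $X$ with a symplectic form $\sigma$ on $X_\reg$ which extends to a resolution \cite{B}. A projective one is \emph{primitive} if $h^1(\cO_X)=0$ and $h^0(\Omega^2_{X_\reg})=1$. We write $A\lesssim B$ if $A\le KB$ for a universal constant $K$, and $A=O(B)$ if $|A|\lesssim B$. For a compact orbifold, $\chi$ is the Euler number of the underlying space and $\orb$ is the orbifold Euler number.

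Let $\dim X=4$. Outside finitely many points, $X$ is locally smooth or of the form $\C^2\times(\text{ADE-singularity})$ \cite[Thm.~2.3]{K}. It is terminal if and only if its singularities are isolated \cite{N1}.

\begin{thm}[Odaka \cite{O}, after \cite{NO} and \cite{XZ}]\label{cone}
Every symplectic singularity is analytically isomorphic to the vertex of a conical symplectic variety $C$. Both steps of its Donaldson--Sun degeneration give $C$, and the Ricci-flat cone metric of $C$ is hyperk\"ahler and quasi-regular.
\end{thm}

In dimension four the transverse metric is a K\"ahler--Einstein metric with bounded potentials on a compact orbifold, hence a smooth orbifold metric (cf.~\cite{LT}). So the link $S$ of $C$ is a compact 3-Sasakian orbifold, and $\Sp(1)$ acts on it. The circle in $\Sp(1)$ generates a $\C^*$-action on $C$ for which $\sigma$ has weight 2 and all non-constant homogeneous functions have positive weights. Its kernel has order $\epsilon\in\{1,2\}$. By a \emph{cone} we mean a four-dimensional $C$ with this metric and this action.

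\begin{lem}\label{finite}
For each $k$, there are only finitely many cones such that all stabilizers of $\C^*$ on $C\setminus0$ have order at most $k$.
\end{lem}

\begin{proof}
Let $R$ be the coordinate ring. Then $\mathrm{Proj}\,R$, with its branch divisor, is a klt log Fano threefold on which $\cO(k!)$ is an ample line bundle. By \cite{Ko}, a power $\cO(k')$ is globally generated, where $k'$ depends only on $k$. As $R$ has rational singularities, $\cO(i)$ has no higher cohomology for $i\ge0$. Castelnuovo--Mumford regularity shows that $R$ is generated in degrees at most $4k'$. By \cite{N3} there are finitely many conical symplectic varieties with given dimension and maximal generating degree.
\end{proof}

\begin{thm}\label{metric}
Let $Y$ be a projective symplectic fourfold with isolated singularities. Then $Y_\reg$ has a Ricci-flat K\"ahler metric for which $\sigma$ is parallel. Near a singular point with cone $C$, in suitable coordinates, the metric and the complex structure differ from those of $C$ by tensors whose $k$-th derivatives are bounded by constant multiples of $r^{\mu-k}$. Here $r$ is the radius of $C$ and $\mu>0$.
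\end{thm}

The metric is constructed in \cite{EGZ}, and $\sigma$ is parallel by \cite[Thm.~A]{GGK}. Zhang \cite{Zh}, following Hein and Sun, proves these asymptotics for every Ricci-flat K\"ahler metric with bounded potential at an isolated log terminal point, provided that the two steps of the degeneration agree and the cone has a smooth link. This holds by Theorem \ref{cone}.

\medskip

Suppose that $C$ is \emph{isolated}, that is, $C\setminus0$ is smooth. We recall some facts from \cite[Ch.~12, 13]{BG}. The effective orbifold $M=S/\Sp(1)$ is self-dual Einstein with $\mathrm{Ric}=12$. Its twistor space is the effective orbifold $Z=(C\setminus0)/\C^*$, whose isotropy groups are cyclic. It has a contact structure
$$0\to D\to T_Z\to L\to0,\qquad \det D=L,\qquad K_Z=L^{-2},$$
with $L$ ample. Since $Z\to M$ is an orbifold $S^2$-bundle and $b_1(M)=b_3(M)=0$, we have
$$\orb(Z)=2\orb(M)>0,\qquad \chi(Z)=2+2b_2(Z).$$
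The degree $L^3$ is proportional to $\vol(M)$, and Bishop's inequality gives $0<L^3\le8$. Since $c_1(L)c_2(D)=\orb(Z)$, every Chern number of $L$ and $D$ is $O(1+\orb(Z))$.

We use Kawasaki's Riemann--Roch theorem \cite{Ka} in the following form. A \emph{sector} $F$ of a compact complex orbifold is a connected component of its inertia orbifold. It carries a tautological element $g$ of the isotropy groups. If $x$ is a Chern root of the part of a bundle on which $g$ acts by $e^{i\theta}$, we call $x+i\theta$ a \emph{twisted root}. Let $\nu=(\nu_j)$ be the twisted roots of the tangent bundle, let $e(F)$ be the Euler class of $F$, and put
$$\langle\varphi\rangle=\sum_F\int_F e(F)\,\varphi(\nu).$$
Then $\chi(\mathcal{E})=\langle \mathrm{ch}(\mathcal{E})/\prod_j(1-e^{-\nu_j})\rangle$, where $\mathrm{ch}$ is formed with twisted roots. The number $\langle1\rangle$ is the Euler number of the underlying space. Replacing $g$ by $g^{-1}$ has the same effect on a term as replacing $\nu$ by $-\nu$. Hence $\langle\varphi\rangle$ depends only on the even part of $\varphi$.

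\medskip

Our main results are the following.

\begin{thm}\label{main1}
There is a finite set of analytic germs such that the germ of any four-dimensional projective symplectic variety at any point is isomorphic to one of them.
\end{thm}

In particular, multiplicities and orders of local fundamental groups on such varieties have universal upper bounds, and so do Cartier indices of $\Q$-Cartier Weil divisors. Normalized local volumes have a universal positive lower bound.

Let $Y$ be a projective symplectic fourfold with isolated singularities. We denote by $\tY\to Y$ the weighted blowing-up of all singular points given by the $\C^*$-actions. It is a compact K\"ahler orbifold. Its exceptional divisor $E$ is the disjoint union of the stacks $[(C\setminus0)/\C^*]$. We have $\cO(E)|_E=\cO(-1)$, $\cO(2)=L$ and $K_{\tY}=3E$.

\begin{thm}\label{main2}
Let $Y$ range over the projective primitive symplectic fourfolds with $\Q$-factorial terminal singularities. Then only finitely many singularities occur. Moreover, the number of singular points of $Y$ and the Betti numbers of $\tY$ are bounded.
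\end{thm}

Both theorems are proved in the next section.

\section{Proof of the main theorems}\label{3}

Until the end of \S\ref{3.4}, $Y$ is as in Theorem \ref{main2} and all cones are isolated. We write $N$ for the number of singular points of $Y$, and $C_y$ and $Z_y$ for the cone and the twistor space at such a point $y$.

\subsection{Positivity of the heat supertrace}

Let $V$ be a K\"ahler fourfold with a parallel symplectic form, possibly incomplete. The Dirac operator $\mathsf{D}=\sqrt2(\bar\partial+\bar\partial^*)$ on $\Lambda^{0,*}$ satisfies $\mathsf{D}^2=\nabla^*\nabla$. Let $f_V(x,t)$ be the supertrace at $(x,x)$ of the kernel of $e^{-t\nabla^*\nabla}$, for the Friedrichs extension. As in Bismut's proof of the index theorem \cite{Bi}, the Feynman--Kac formula gives
$$f_V(x,t)=\int\det(1-g_\gamma)\,d\mathcal{W}_{x,t}(\gamma).$$
Here $\mathcal{W}_{x,t}$ is the unnormalized Wiener measure on loops in $V$ of duration $t$ based at $x$, and $g_\gamma$ is the holonomy on $T^{1,0}_xV$. The eigenvalues of $g_\gamma$ are of the form $e^{\pm i\theta_1},e^{\pm i\theta_2}$, so the integrand is non-negative. Therefore
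\begin{equation}\label{mono}
f_V(\phi(x),t)\ge f_{V'}(x,t)\ge0
\end{equation}
for every holomorphic local isometry $\phi:V'\to V$. Indeed, the middle term is the integral over those loops which lift to loops at $x$.

For a cone we write $f_C=f_{C\setminus0}$ and define
\begin{equation}\label{kappa}
\kappa(C)=\int_C f_C(x,1)\,dx=\frac12\int_S\int_0^\infty f_C(x,t)\,\frac{dt}{t}\,dx .
\end{equation}
The two expressions agree because $f_C(rx,1)=r^{-8}f_C(x,r^{-2})$.

\begin{prop}\label{sum}
We have $\sum_{y\in\mathrm{Sing}(Y)}\kappa(C_y)\le3$.
\end{prop}

\begin{proof}
We use the metric of Theorem \ref{metric} on $V=Y_\reg$, and first check the McKean--Singer formula. The Sobolev inequality holds on $V$, so the scalar heat kernel is bounded for each $t>0$. By the Feynman--Kac formula, $e^{-t\nabla^*\nabla}$ is then of trace class. Let $\varphi$ be an eigenform with eigenvalue $\lambda$. Then $\psi=\mathsf{D}\varphi$ is smooth, lies in $L^2$ and satisfies $\nabla^*\nabla\psi=\lambda\psi$. We must show that $\psi\in W^{1,2}_0$.

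For a compactly supported Lipschitz function $\eta$ we have
\begin{equation}\label{cacc}
\|\nabla(\eta\psi)\|^2=\lambda\|\eta\psi\|^2+\|\,|d\eta|\,\psi\|^2 .
\end{equation}
The Hardy constant of a cone of real dimension 8 is 9. So the left side is at least $8\|\eta\psi/r\|^2$ if $\eta$ is supported close to a singular point. Take for $\eta$ a fixed cut-off function times $\min(1,(r-s)_+/\varepsilon)$, and let $s\to0$. In the limit $|d\eta|^2\le2\eta^2/r^2$ near the point. Hence $6\|\eta\psi/r\|^2$ is bounded independently of $\varepsilon$. Thus $\psi/r\in L^2$, and (\ref{cacc}) shows that $\psi\in W^{1,2}_0$.

It follows that $\mathsf{D}$ identifies the even and odd eigenspaces for $\lambda>0$. The forms in the kernel are parallel, so they are conjugates of holomorphic forms. Since $Y$ is primitive, $\int_Vf_V(x,t)\,dx\le3$ for all $t$.

Choose relatively compact smooth domains $\Omega_y\subset C_y\setminus0$. The metric of $V$ on $\sqrt t\,\Omega_y$, divided by $t$, converges smoothly to the cone metric on $\Omega_y$ as $t\to0$, and the Dirichlet heat kernels converge. By (\ref{mono}) we get $\sum_y\int f_{\Omega_y}(x,1)\,dx\le3$. Now let $\Omega_y$ exhaust $C_y\setminus0$.
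\end{proof}

The next lemma shows that $f_C$ detects the Weyl curvature $W$ of $M$. It requires no bound on injectivity radii or on isotropy groups.

\begin{lem}\label{local}
There is a universal $c>0$ with the following property. Let $p\in M$ and $0<a\le1$. Assume that $|W|\le4a^{-2}$ on $B(p,a/4)$ and that $|W(p)|\ge a^{-2}/2$. Then $f_C(x,t)\ge ca^{-4}$ for all $x\in S$ over $p$ and all $t\in[a^2,2a^2]$.
\end{lem}

\begin{proof}
Pull back the metric of $M$ by the orbifold exponential map at $p$ to a ball $U$ of radius $\varepsilon a$, where $\varepsilon$ is small and universal. We work in radial gauge. Let $a\theta$ be the $\HH$-valued orthonormal coframe of $U$, and let $a^2\omega_+$ and $\omega_-$ be the $\mathrm{Im}\,\HH$-valued connection forms of the two spinor bundles. The self-dual Einstein structure equations are
$$d\theta+a^2\theta\wedge\omega_++\omega_-\wedge\theta=0,\qquad d\omega_++a^2\omega_+\wedge\omega_+=\bar\theta\wedge\theta .$$
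We rescale the coordinates of $U$ by $a^{-1}$. The derivative estimates for Einstein metrics and the second equation show that $\theta$ and $\omega_\pm$ are uniformly bounded in every $C^k$.

There is a holomorphic local isometry $U\times\HH^*\to C\setminus0$ sending $(0,1)$ to $x$, where the source has Swann's metric $|dq+a^2\omega_+q|^2+a^2|q|^2|\theta|^2$ \cite{Sw}. In the coframe $(dq+a^2\omega_+q,\;a\theta q)$ its Levi-Civita connection has the matrix
$$\Theta=\begin{pmatrix}a^2\omega_+&-a\bar\theta\\ a\theta&\omega_-\end{pmatrix},$$
since the structure equations say exactly that $\Theta$ is torsion-free. Write the parallel transport along a path as
$$g=\begin{pmatrix}1+a^2x_{11}&ax_{12}\\ ax_{21}&x_{22}\end{pmatrix}.$$
The equation $dg=-\Theta g$ becomes
\begin{equation}\label{ode}
\begin{aligned}
dx_{11}&=-\omega_+(1+a^2x_{11})+\bar\theta x_{21},& dx_{12}&=-a^2\omega_+x_{12}+\bar\theta x_{22},\\
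dx_{21}&=-\theta(1+a^2x_{11})-\omega_-x_{21},& dx_{22}&=-a^2\theta x_{12}-\omega_-x_{22}.
\end{aligned}
\end{equation}
Moreover
$$\det(1-g)=a^4P,\qquad P=\det{}_{\C}\begin{pmatrix}x_{11}&x_{12}\\ x_{21}&x_{22}-1\end{pmatrix}.$$

Put $q=1+aq'$ and divide the metric by $a^2$. Let $\Omega$ be a small fixed ball around the origin in the rescaled coordinates. By (\ref{mono}),
\begin{equation}\label{lower}
a^4f_C(x,t)\ge\int P\,d\mathcal{W}^{\Omega}_{0,t/a^2}.
\end{equation}
Suppose the lemma fails along a sequence. We may assume that $a$, $t/a^2$, $\theta$ and $\omega_\pm$ converge, the forms in $C^\infty$. Then the metrics on $\Omega$ and the coefficients of the affine linear system (\ref{ode}) converge, even if $a\to0$. Since $P$ is a polynomial of degree 4, the right side of (\ref{lower}) is a fixed linear combination of entries of the Dirichlet heat kernel of the induced connection on $\mathrm{Sym}^4(\mathbb{R}\oplus\HH^4)$. It therefore converges to the same integral for the limit data.

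In the limit $P\ge0$ still holds on all smooth loops. By the support theorem for pinned diffusions \cite{AKS}, the limit integral is positive as soon as $P\ne0$ on one smooth loop in $\Omega$. So it suffices to find such a loop. Note that the limit has $W(0)\ne0$.

\smallskip\noindent{\bf Case 1.} The limit of $a$ is positive.\\
Then $\Omega$ is a non-flat hyperk\"ahler manifold with a vector field $v=r\partial_r$ such that $\nabla v=\mathrm{id}$. Its holonomy group is $\Sp(2)$, $\Sp(1)\times\Sp(1)$ or $\Sp(1)\times1$. The curvature kills $v$, and non-zero elements of $\mathfrak{sp}(1)$ are invertible. So in the last case $v$ would lie in the flat parallel summand on an open set, contradicting $\nabla v=\mathrm{id}$. In the other two cases some holonomy has no eigenvalue 1.

\smallskip\noindent{\bf Case 2.} The limit of $a$ is zero.\\
Then $|\theta|^2$ is a non-flat metric on a 4-ball with holonomy in $\Sp(1)$, and $(x_{22},x_{21})$ is its affine holonomy. Suppose that the affine holonomy group contains no non-trivial translation. It is then isomorphic to a connected subgroup of $\Sp(1)$, hence it is compact and has a fixed point. This gives a vector field $v$ with $\nabla v=-\mathrm{id}$. The curvature kills $v$, which has only isolated zeros, so the metric is flat. This is a contradiction. Thus some loop has $x_{22}=1$ and $x_{21}\ne0$. The identity $g^*g=1$ gives $x_{12}=-\bar x_{21}x_{22}$ in the limit, and so $P=|x_{21}|^4\ne0$.
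\end{proof}

The argument of Case 1 also shows that $\kappa(C)>0$ if $C$ is not flat. A flat singular isolated cone is $\C^4/G$, where the non-trivial elements of $G$ have no eigenvalue 1. Hence
\begin{equation}\label{pos}
\kappa(C)>0\quad\text{for every singular isolated cone }C.
\end{equation}

\subsection{The Euler number of $M$}

\begin{prop}\label{euler}
For every isolated cone, $\orb(M)\lesssim1+\kappa(C)$.
\end{prop}

Lemma \ref{local} sees only the balls on which the curvature is almost maximal. We control the regions between them by the Chern--Gauss--Bonnet formula. A related use of transgression appears in \cite{CT}.

\begin{proof}
\emph{Step 1.} Put $a(p)=\min(1,|W(p)|^{-1/2})$ and
$$G=\{p\mid a(p)<1\text{ and }a(p)\le a(p')+\dist(p,p')\text{ for all }p'\in M\}.$$
Choose a maximal set of points $p_j\in G$ such that the balls $B(p_j,a_j/4)$ are disjoint, where $a_j=a(p_j)$. On $B(p_j,a_j/2)$ we have $|W|\le4a_j^{-2}$. By the derivative estimates, Lemma \ref{local} applies with $a=a_j$ at every point of $B(p_j,\varepsilon a_j)$, for a universal $\varepsilon<1/4$. By (\ref{kappa}) and the Bishop--Gromov inequality,
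\begin{equation}\label{vj}
\sum_j a_j^{-4}\,\vol B(p_j,a_j)\lesssim\kappa(C).
\end{equation}

\emph{Step 2.} Define
$$u=\min\Big(1,\ \min_j\big(\dist(\cdot,p_j)^2+a_j^2\big)\Big),\qquad\rho=\sqrt u .$$
The function $\rho$ is 1-Lipschitz. We claim that $\rho\le3a$. Indeed, if $a(p)<1$, a point $p'$ minimizing $a+\dist(p,\cdot)$ lies in $G$. By maximality, $|a(p')-a_j|\le\dist(p',p_j)\le(a(p')+a_j)/4$ for some $j$. Hence $\rho(p)\le\dist(p,p')+3a(p')\le3a(p)$. In particular $|\mathrm{Rm}|\lesssim\rho^{-2}$.

By Laplacian comparison, $\mathsf{m}=8-\Delta u$ is a non-negative measure. Put $h=1-|\nabla\rho|^2$. Almost everywhere, either $u=h=1$, or the minimum is attained at some $j$ and $h=a_j^2/u$. Integration by parts gives $\int u^{-2}\Delta u=8\int u^{-2}(1-h)$. Therefore
\begin{equation}\label{mass}
\frac18\int_M\rho^{-4}\mathsf{m}=\int_M\rho^{-4}h\le\vol(M)+\sum_j\int_M\frac{a_j^2}{(\dist(\cdot,p_j)^2+a_j^2)^3}\lesssim1+\kappa(C).
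\end{equation}
The last inequality follows from (\ref{vj}) and the Bishop--Gromov inequality on dyadic annuli.

\emph{Step 3.} Consider an exponential chart at $p$ whose radius is a small universal multiple of $\rho(p)$. It has bounded geometry at scale $\rho(p)$. In this chart $\mathrm{Hess}\,u$ is bounded above by a universal constant. To see this at a point where the minimum is attained at $j$, let $d\le\rho$ be its distance from $p_j$. Let $p'$ be the point at distance $s=\min(d,\varepsilon\rho)$ on a minimal geodesic towards $p_j$. Then $(\dist(\cdot,p')+d-s)^2+a_j^2$, with the distance taken in the chart, is an upper barrier with bounded Hessian. It follows that $|\mathrm{Hess}\,u|\lesssim1+\mathsf{m}$ and $|\mathrm{Hess}\,\rho|\lesssim(1+\mathsf{m})/\rho$ as measures.

For small $\eta>0$, let $\av_p$ denote the average over the ball of radius $\eta\rho(p)$ in this chart. Define $\xi(p)\in T_pM$ by transporting $\nabla\rho$ radially to $p$ and averaging it over this ball against a fixed smooth radial weight. The Poincar\'e inequality and $|\nabla\rho|\ge1-h$ give
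$$|\xi(p)|\ge1-\av_p(h)-K\eta\,(1+\av_p(\mathsf{m}))$$
with $K$ universal. Fix $\eta\le1/(4K)$. Then $\xi$ is a Lipschitz vector field on the orbifold $M$ with $|\nabla\xi|\lesssim\rho^{-1}$, and $\av_p(h+\mathsf{m})\ge1/4$ wherever $|\xi(p)|\le1/2$.

Let $\Phi$ be the Thom form of $TM$ built from the connection and supported in the disc bundle of radius $1/2$ \cite{MQ}. Then $|\xi^*\Phi|\lesssim(|\mathrm{Rm}|+|\nabla\xi|^2)^2\lesssim\rho^{-4}$, and so
$$\orb(M)=\int_M\xi^*\Phi\lesssim\int_{|\xi|\le1/2}\rho^{-4}\lesssim\int_M\rho(p)^{-4}\av_p(h+\mathsf{m})\,dp\lesssim\int_M\rho^{-4}(h+\mathsf{m}).$$
The last step holds because reversing geodesic segments preserves the Liouville measure of $TM$, and $\rho$ takes comparable values at the two ends. Now apply (\ref{mass}).
\end{proof}

\subsection{Isotropy groups of $Z$}

Let $m=m(z)$ be the order of the isotropy group at $z\in Z$. This group acts on $D_z$ with weights $a,b\in\mathbb{Z}/m$, where $\gcd(a,b,m)=1$, and on $L_z$ with weight $a+b$. Put
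$$n_1=\gcd(a,m),\qquad n_2=\gcd(b,m),\qquad n_3=\gcd(a+b,m).$$
These numbers are pairwise coprime, and $n_3\le2$ because $\sigma$ has weight 2. Thus the locus where $m>1$ consists of points and of curves $\Gamma$ of two kinds. We write $n=n_\Gamma$ for the generic value of $m$ on $\Gamma$.

A \emph{Legendrian} curve is tangent to $D$. Its generic isotropy group acts on the normal bundle and on $L$ through one faithful character. A \emph{transversal} curve has $n=2$ and $T_\Gamma=L|_\Gamma$, and its involution acts on $D$ by $-1$. We regard $\Gamma$ as an effective orbifold curve and put $d_\Gamma=\deg L|_\Gamma>0$. For a transversal curve, $\orb(\Gamma)=d_\Gamma$.

We call $z$ \emph{special} if $m>\max(n_1,n_2,n_3)$. Then $m\ge3$. A special point is \emph{scalar} if $a=b$. A scalar point lies on no Legendrian curve. For a special point put
$$s(z)=\frac1m\sum_{j\bmod m}\cot\frac{\pi aj}m\cot\frac{\pi bj}m,\qquad
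\delta(z)=\frac{m^2+2-n_1^2-n_2^2-n_3^2}m-3s(z),$$
where $\cot$ is given the value 0 at its poles. We also put $\ell(n)=n-1/n$.

\begin{lem}\label{delta}
We have $\delta(z)\ge1$. If $z$ is not scalar, then $\delta(z)\ge m/30$.
\end{lem}

\begin{proof}
Put $k_i=m/n_i\ge2$ and $Q=\sum_j(\cot\frac{\pi aj}m-\cot\frac{\pi bj}m)^2$. From the identity $\sum_{j=1}^{k-1}\cot^2(\pi j/k)=(k-1)(k-2)/3$ we get
$$3s(z)=\frac12\sum_{i=1,2}\Big(k_i-3+\frac2{k_i}\Big)-\frac{3Q}{2m}.$$
If $n_1=n_2=1$, then $\delta=3-(2+n_3^2)/m+3Q/2m\ge1+3Q/2m$. If moreover $a\ne b$, the term with $aj=1$ gives $\sqrt Q\ge\cot\frac\pi m-\cot\frac{2\pi}m\ge\frac m{2\pi}$. This proves the claim in this case.

Otherwise we may assume $n_1>n_2$, and we have
$$\delta\ge m\Big(1-\frac1{k_1^2}-\frac1{k_2^2}-\frac1{2n_1}-\frac1{2n_2}\Big)+2-\frac2m.$$
If $n_2\ge2$, the bracket is at least $1-\frac14-\frac19-\frac16-\frac14=\frac29$. If $n_2=1$, the right side equals $m(\frac12-\frac1{k_1^2}-\frac1{2n_1})+2-\frac3m$. This is at least $1+m/12$ unless $k_1=n_1=2$, in which case $m=4$ and it equals $5/4$.
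\end{proof}

Let $I(Z)=\int_Zm\,d\chi$ be the integral of the constructible function $m$ with respect to the Euler number.

\begin{lem}\label{identity}
We have
\begin{equation}\label{rr}
3\sum_zs(z)+\sum_{\Gamma\ \mathrm{Leg.}}\ell(n_\Gamma)\big(\orb(\Gamma)-d_\Gamma\big)=3\chi(Z)-12+L^3-2\orb(Z)
\end{equation}
and
\begin{equation}\label{I}
I(Z)=3\chi(Z)-12+L^3-\orb(Z)+\sum_\Gamma\ell(n_\Gamma)d_\Gamma+\sum_z\delta(z).
\end{equation}
Here $z$ runs over the special points. In (\ref{I}), $\Gamma$ runs over the curves of both kinds.
\end{lem}

\begin{proof}
Let $\alpha,\beta$ be the twisted roots of $D$ and put $\lambda=\alpha+\beta$. For $u\in\mathbb{Z}$,
\begin{equation}\label{hilb}
\chi(L^{u-1})=\Big\langle\frac{e^{u\lambda}}{8\sinh\frac\lambda2\sinh\frac\alpha2\sinh\frac\beta2}\Big\rangle .
\end{equation}
Taking the even part for $u=1$ gives $4=\chi(Z)+\langle\coth\frac\alpha2\coth\frac\beta2\rangle$. In the last term, the trivial sector contributes $(L^3-2\orb(Z))/3$. The zero-dimensional sectors at $z$ contribute $-s(z)$, and a transversal curve contributes 0. A Legendrian curve contributes
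$$\frac1n\sum_{j=1}^{n-1}\frac{d_\Gamma-\orb(\Gamma)}{\sin^2(\pi j/n)}=\frac{\ell(n)}3\big(d_\Gamma-\orb(\Gamma)\big).$$
This proves (\ref{rr}).

Let $\Gamma^\circ$ be $\Gamma$ minus its special points. Then
$$I(Z)-\orb(Z)=\sum_\Gamma\ell(n_\Gamma)\chi(\Gamma^\circ)+\sum_z\ell(m(z)),\qquad
\chi(\Gamma^\circ)=\orb(\Gamma)-\sum_{z\in\Gamma}\frac{n_\Gamma}{m(z)}.$$
Substituting (\ref{rr}) gives (\ref{I}).
\end{proof}

We collect the positive terms in the invariant
$$\tau(C)=b_2(Z)+\sum_\Gamma\ell(n_\Gamma)d_\Gamma+\sum_z\delta(z).$$
It does not directly bound the orders of scalar points or of Legendrian curves. Moreover, these can cancel in (\ref{rr}) if there are curves of higher genus. We exclude this with the next lemma.

\begin{lem}\label{sections}
Let $\Gamma$ be a Legendrian curve of positive genus without special points. Then $h^0(Z,L^l)\le1$ for $0\le l<n_\Gamma$.
\end{lem}

\begin{proof}
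The normal bundle $\mathcal{N}$ of a Legendrian curve is the bundle of 1-jets of $L|_\Gamma$. Hence $\mathcal{A}=\mathcal{N}^*\otimes L$ is the Atiyah extension $0\to\cO\to\mathcal{A}\to T_\Gamma\to0$, which does not split since $d_\Gamma\ne0$. Filter $H^0(Z,L^l)$ by the order $j$ of vanishing along $\Gamma$. The $j$-th quotient embeds in $H^0(\Gamma,\mathrm{Sym}^j\mathcal{A}\otimes L^{l-j})$.

Invariance under the generic isotropy group forces $j\equiv l\bmod n_\Gamma$, so $j\ge l$. For $j>l$ the bundle is filtered by line bundles of negative degree. For $j=l$ the space of sections is one-dimensional. This is clear if $\deg T_\Gamma<0$. In genus one it holds because $\mathrm{Sym}^l\mathcal{A}$ is the indecomposable unipotent bundle of rank $l+1$ \cite{At}.
\end{proof}

\begin{prop}\label{proper}
For each $K$, there are only finitely many isolated cones with $\orb(Z)\le K$ and $\tau(C)\le K$.
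\end{prop}

\begin{proof}
By Lemma \ref{finite} it is enough to bound $m$ in terms of $K$. By Lemma \ref{delta} there are at most $K$ special points, and the non-scalar ones have order at most $30K$. So a Legendrian curve through a special point has $n_\Gamma\le30K$, and its degree has bounded denominator. Any other Legendrian curve has $d_\Gamma\ge1/n_\Gamma$. A transversal curve without special points has $d_\Gamma=2$. Since $\sum\ell(n_\Gamma)d_\Gamma\le K$, the number of curves is bounded. Their genera are bounded as well, because
$$K\ge\orb(Z)=\chi(Z)-\sum_\Gamma\Big(1-\frac1{n_\Gamma}\Big)\chi(\Gamma^\circ)-\sum_z\Big(1-\frac1{m(z)}\Big).$$

We claim that $n_\Gamma$ is bounded for the curves of Lemma \ref{sections}. Suppose that it tends to infinity along a sequence of cones. After passing to a subsequence, the order of each special point and of each curve either is constant or tends to infinity. In the second case we call the point or curve \emph{large}. A large point is scalar, and a large curve is Legendrian without special points. Let $k$ be a common multiple of the constant orders.

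Consider the contributions to $P(u)=\chi(L^{u-1})$ in (\ref{hilb}). A sector on which $g$ acts on $L$ by $\zeta$ contributes $\zeta^u$ times a polynomial in $u$ of degree at most 3. A set of sectors closed under inversion contributes an odd function of $u$. The zero-dimensional sectors at a large point of order $m$ contribute
$$\frac1m\sum_{\xi^m=1,\ \xi^2\ne1}\frac{\xi^{2u+2}}{(\xi^2-1)(\xi-1)^2}.$$
A large curve of order $n$ contributes a linear combination of
$$\sum_{\xi^n=1,\ \xi\ne1}\frac{u\,\xi^{u+1}}{(\xi-1)^2}\qquad\text{and}\qquad\sum_{\xi^n=1,\ \xi\ne1}\frac{\xi^{u+1}(\xi+1)}{(\xi-1)^3}.$$
In each of these sums, the fourth forward difference in $u$ of the summand is, for $u\ge0$, a polynomial in $\xi$. This polynomial vanishes at the omitted roots of unity, and its exponents lie between 1 and $2u+6$. Its sum is therefore zero once the order exceeds $2u+6$. So, far along the sequence, each large point or curve contributes a polynomial of degree at most 3 on the range $0\le u\le7k$. This polynomial vanishes at 0, because the contribution is odd. On this range we obtain
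$$P(u)=\sum_{\zeta^k=1}\zeta^uP_\zeta(u),\qquad\deg P_\zeta\le3,\qquad P_1(0)=0.$$

By Kodaira vanishing and Lemma \ref{sections}, $P(u)\in\{0,1\}$ for $1\le u\le7k$. On each residue class modulo $k$, the right side is thus a polynomial of degree at most 3 which takes one value four times, and so it is constant. Hence all $P_\zeta$ are constant, and the mean of $P(1),\dots,P(k)$ is $P_1=0$. This contradicts $P(1)=1$ and proves the claim.

The only orders not yet bounded are those of scalar points and of rational Legendrian curves without special points. They contribute $(m-1)(m-2)/m$ and $2\ell(n_\Gamma)-\ell(n_\Gamma)d_\Gamma\ge2\ell(n_\Gamma)-K$ to the left side of (\ref{rr}). All other terms of (\ref{rr}) are bounded, so these orders are bounded too.
\end{proof}

\subsection{The terminal case}\label{3.4}

Put $h^{p,q}=h^{p,q}(\tY)$ and
$$\Lambda=\sum_{p,q}(-1)^{p+q}\big(1-3(p-2)^2\big)h^{p,q}=h^{2,2}+2h^{2,1}-4h^{1,1}-4h^{3,1}-64.$$
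When $Y$ is smooth, the relation of \cite{LW} and \cite{Sa} says that $\Lambda=0$. By Propositions \ref{sum} and \ref{euler}, all $\orb(Z_y)$ are bounded by a universal constant.

\begin{lem}\label{lw}
We have $\Lambda=\sum_y\big(\chi(Z_y)-\frac{\epsilon_y}4I(Z_y)\big)+O(N)$.
\end{lem}

\begin{proof}
Let $\nu_1,\dots,\nu_4$ be the twisted roots of $T_{\tY}$. Riemann--Roch gives
$$\sum_p(-1)^pe^{(p-2)t}\chi(\Omega^p_{\tY})=\Big\langle\prod_i\Big(\cosh\frac t2-\sinh\frac t2\coth\frac{\nu_i}2\Big)\Big\rangle.$$
Applying $1-3\,d^2/dt^2$ at $t=0$, we get
$$\Lambda=\Big\langle-2-\frac32\sum_{i<j}\coth\frac{\nu_i}2\coth\frac{\nu_j}2\Big\rangle.$$
The trivial sector contributes $-\frac12c_1c_3=\frac32c_3\cdot E$. This is a sum of Chern numbers on the $Z_y$, so it is $O(N)$.

The other sectors are the non-trivial sectors of $E$. On them the roots are $-H,2H,\alpha,\beta$, where $H$ is the twisted root of $\cO(1)$ and $\alpha+\beta=2H$. By the addition formulas the integrand equals
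$$1+\frac3{4\sinh^2\frac H2}-\frac32\cdot\frac{\cosh H-1}{\sinh\frac\alpha2\sinh\frac\beta2}.$$
Fix a component of $E$. Summed over all its sectors, the last fraction gives $4\chi(\cO)-8\chi(\cO(-1))=4$ by Riemann--Roch. Its trivial sector gives a Chern number, so its sum over the non-trivial sectors is $O(1)$. The isotropy group of $E$ over $z\in Z$ has order $m'=\epsilon m(z)$ and acts faithfully on $\cO(1)$. So the first two terms give
$$\int_Z\frac1{m'}\sum_{j=1}^{m'-1}\Big(1-\frac3{4\sin^2(\pi j/m')}\Big)d\chi=\chi(Z)-\frac\epsilon4I(Z)-\frac3{4\epsilon}\orb(Z).\qedhere$$
\end{proof}

\begin{lem}\label{hodge}
Put $b=b_2(Y)-2$. Then
$$h^{3,1}\le h^{1,1}=b+N,\qquad h^{2,2}\ge\frac{b(b+1)}2+\sum_yb_2(Z_y).$$
\end{lem}

\begin{proof}
The equality holds because $Y$ is $\Q$-factorial with rational singularities \cite[(12.1.6)]{KM}.

For $k\ge1$, Nakano vanishing and $h^{2,0}(E)=0$ show that $\Omega^3_E(-k)$ and $\Omega^2_E(1-k)$ have no sections. Hence $H^1(\Omega^3_{\tY})\to H^1(\Omega^3_{\tY}(*E))$ is injective. Likewise $H^1$ vanishes for $\cO_E$, $\cO_E(-k)$ and $\Omega^1_E(-k)$. Filtering by the sheaves $\Omega^1_{\tY}(\log E)(kE)$, we see that $H^1(\Omega^1_{\tY})\to H^1(\Omega^1_{\tY}(*E))$ is surjective. Since $\sigma$ identifies $\Omega^1_{\tY}(*E)$ with $\Omega^3_{\tY}(*E)$, we get $h^{3,1}\le h^{1,1}$.

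By the Fujiki relation \cite[\S5]{BL}, the intersection form is non-degenerate on $\mathrm{Sym}^2H^{1,1}(Y)$. By the hard Lefschetz theorem on $E$, its pull-back to $H^2(E)$ under the Gysin map is also non-degenerate. So both spaces embed in $H^{2,2}(\tY)$. They are orthogonal, and the last inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By (\ref{I}) and $\chi(Z)=2+2b_2(Z)$, we have
$$b_2(Z_y)-\chi(Z_y)+\frac{\epsilon_y}4I(Z_y)\ge\frac14\tau(C_y)-O(1).$$
Lemmas \ref{lw} and \ref{hodge} then give a universal constant $K$ such that
\begin{equation}\label{final}
b_2(Y)^2+\sum_y\tau(C_y)\le K(1+N).
\end{equation}
By Proposition \ref{proper}, the cones $C_y$ with $\tau(C_y)\le2K$ belong to a finite set. The metric of a cone is unique up to automorphism \cite{NS}. So by (\ref{pos}), $\kappa$ is at least some $\kappa_0>0$ on this set. By Proposition \ref{sum}, at most $3/\kappa_0$ singular points have $\tau\le2K$. If $N'$ is the number of the others, (\ref{final}) gives $2N'\le1+N'+3/\kappa_0$. Hence $N$ is bounded.

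Now (\ref{final}) bounds $b_2(Y)$ and every $\tau(C_y)$. By Proposition \ref{proper} again, only finitely many cones occur. Then $\Lambda$ is bounded by Lemma \ref{lw}. Together with Lemma \ref{hodge}, this bounds all the Hodge numbers of $\tY$.
\end{proof}

\subsection{The general case}

Let $X$ be a projective primitive symplectic fourfold, and let $\pi:Y\to X$ be a $\Q$-factorial terminalization \cite{BCHM}. Theorem \ref{main2} applies to $Y$. The fibers of $\pi$ are isotropic, so they have dimension at most 2.

\begin{lem}\label{fibers}
There is a universal $K$ such that every fiber of $\pi$ has at most $K$ two-dimensional components, and every transversal ADE-singularity of $X$ has rank at most $K$.
\end{lem}

\begin{proof}
The map $\psi:\tY\to X$ is semismall outside finitely many points. By the decomposition theorem, $R\psi_*\Q[4]$ is a sum of complexes supported at points and of unshifted intersection complexes with positive-dimensional supports. The latter have no costalks in degree 0. Hence $H_4(\psi^{-1}(x),\Q)\to H^4(\tY,\Q)$ is injective. The two-dimensional components of $\pi^{-1}(x)$ give components of $\psi^{-1}(x)$, so there are at most $b_4(\tY)$ of them.

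Over a two-dimensional stratum of $X$, the map $\pi$ is the minimal resolution in the transversal direction. Monodromy acts on the Dynkin diagram with orbits of size at most 3. The orbits correspond to exceptional prime divisors, whose classes are linearly independent. So the rank is at most $3b_2(Y)$.
\end{proof}

Fix $x\in X$ and let $C$ be its cone, which need not be isolated. Vector fields lift to $Y$, since they lift in codimension one and the tangent sheaf is reflexive. Thus near $F=\pi^{-1}(x)$ the map $\pi$ agrees with a $\C^*$-equivariant projective crepant morphism $\tC\to C$ (cf.~\cite[Appendix]{N2}). For a fixed point $y\in F$, let $w(y)$ be the largest absolute value of a weight on the Zariski tangent space $T_y\tC$.

\begin{lem}\label{descend}
There are universal $c,w_0>0$ with the following property. If $w(y)\ge w_0$, then there is a non-trivial orbit $\C^*p\subset F$ with $\lim_{t\to\infty}tp=y$ whose stabilizer has order at least $c\,w(y)$.
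\end{lem}

\begin{proof}
By Theorem \ref{main2}, the germ $(\tC,y)$ is that of one of finitely many cones $\mathrm{Spec}\,R$, including $\C^4$. Fix a maximal torus $T$ of automorphisms of the completion which contains the conical action. Our action is conjugate to a cocharacter $\lambda$ of $T$. The weights of $R$ span a strictly convex polyhedral cone. Let $\chi_1,\dots,\chi_r$ be the primitive generators of its extremal rays.

Let $\chi_0$ be the weight of the volume form. It lies in the interior of this cone, because its value on a non-zero element of the dual cone is the log discrepancy of the corresponding valuation. So $\chi_0=\sum c_i\chi_i$ with all $c_i>0$. On the other hand $\chi_0(\lambda)=4$, since $\sigma$ has weight 2. Thus, if $w(y)$ is large, $\chi_i(\lambda)\le-c\,w(y)$ for some $i$. The ring $\bigoplus_kR_{k\chi_i}$ is a quotient of $R$. It defines a subvariety of positive dimension on which $T$ acts through $\chi_i$, and we take an orbit in it. The image of this orbit in $C$ tends to the vertex as $t\to\infty$, so the orbit lies in $F$.
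\end{proof}

\begin{prop}\label{stab}
The stabilizers of $\C^*$ on $C\setminus0$ have universally bounded order.
\end{prop}

\begin{proof}
If a non-trivial orbit in $\tC$ has stabilizer of order $m$, then its limit $y$ as $t\to0$ has a positive weight divisible by $m$. So $w(y)\ge m$. Suppose that a point of $C\setminus0$ has a stabilizer of very large order $m$. Its fiber in $\tC$ is a point or a tree of projective lines, and so it contains a point with the same stabilizer. Applying Lemma \ref{descend} repeatedly, we obtain a chain of fixed points $y_0,y_1,\dots$, joined by orbits in $F$, with $w(y_i)\ge c^im$. These points are distinct, because the weight of a linearized ample line bundle is strictly monotone along the chain. The number of steps during which $w(y_i)\ge\max(w_0,5)$ tends to infinity with $m$.

Call a fixed point \emph{ordinary} if it is smooth and has at most one negative weight. If a smooth fixed point has two negative weights, the points tending to it as $t\to\infty$ form a two-dimensional subset of $F$. These subsets are disjoint. So by Lemma \ref{fibers} and Theorem \ref{main2}, the number of fixed points which are not ordinary is bounded. If $m$ is large enough, the chain therefore contains $K+2$ consecutive ordinary points with $w\ge5$, where $K$ is as in Lemma \ref{fibers}. Let $\Gamma_0,\dots,\Gamma_K$ be the closures of the orbits joining them.

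The weights at such a point are $j,2-j,k,2-k$ with $j\ge5$ and $k\in\{1,2\}$. In linearizing coordinates the outgoing orbit is the axis of weight $2-j$, and its stabilizer has order $j-2\ge3$. At the next point it must therefore be the axis of the largest weight, and that weight is $j-2$. So $\Gamma_i$ is a smooth rational curve in $\tC_\reg$, and $\sigma$ pairs the tangent lines of $\Gamma_i$ and $\Gamma_{i+1}$ non-trivially.

The equivariant bundle $T_{\Gamma_i}^\perp/T_{\Gamma_i}$ has the form $\cO(d)\oplus\cO(-d)$. Its weights at both ends lie in $\{0,1,2\}$, and they differ by $\pm d(j-2)$. Hence $d=0$, and the normal bundle is an extension
$$0\to\cO^{\oplus2}\to\mathcal{N}_{\Gamma_i}\to\cO(-2)\to0.$$
The symplectic form identifies $H^1(\mathcal{N}_{\Gamma_i})$ with $H^1(K_{\Gamma_i})$, and this map kills the obstructions to deforming $\Gamma_i$ (\cite{R}; see also \cite{KL}). So the small deformations of $\Gamma_i$ form a smooth two-dimensional family. They sweep out a smooth hypersurface germ $D_i$, whose tangent bundle along $\Gamma_i$ is $T_{\Gamma_i}^\perp$. In particular $\Gamma_i$ meets $D_{i+1}$ transversally.

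Since $\dim F\le2$, we can choose a small deformation $\Gamma_0'$ of $\Gamma_0$ which is not contained in $F$. It meets $D_1$, and hence it meets a small deformation $\Gamma_1'$ of $\Gamma_1$. Continuing, we get a connected chain of $K+1$ compact curves. As $C$ is affine, this chain lies in the fiber over one point of $C\setminus0$. This contradicts the bound on the rank in Lemma \ref{fibers}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If $X$ is primitive, apply Theorem \ref{cone}, Proposition \ref{stab} and Lemma \ref{finite}.

Otherwise we use the decomposition theorem \cite{HP}, \cite{GGK}. It gives a quasi-\'etale Galois cover $X'\to X$, where $X'$ is an abelian fourfold or a product of two surfaces, each of which is abelian or a $K3$ surface with ADE-singularities. The stabilizer of a point of $X'$ has a subgroup of index at most 2 which acts symplectically on each factor. A finite group acting faithfully and symplectically on a $K3$ surface has order at most 960 \cite{Mu}. A finite group acting faithfully on an abelian factor with a fixed point embeds in $\mathrm{GL}_8(\mathbb{Z})$. The ADE-singularities of the factors have rank at most 19. So every singularity of $X$ is a quotient of $\C^4$ by a group of bounded order, and there are finitely many of these.
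\end{proof}

\noindent{\bf Remark.} A compact K\"ahler primitive symplectic variety has a projective locally trivial deformation \cite{BL}. Hence Theorem \ref{main1} also covers all compact K\"ahler primitive symplectic fourfolds.

\begin{thebibliography}{BBFJLS}
\small
\bibitem[AKS]{AKS} S. Aida, S. Kusuoka and D. Stroock, On the support of Wiener functionals, Pitman Res. Notes Math. 284 (1993).
\bibitem[At]{At} M. Atiyah, Vector bundles over an elliptic curve, Proc. London Math. Soc. 7 (1957).
\bibitem[BL]{BL} B. Bakker and C. Lehn, The global moduli theory of symplectic varieties, J. Reine Angew. Math. 790 (2022).
\bibitem[B]{B} A. Beauville, Symplectic singularities, Invent. Math. 139 (2000).
\bibitem[BBFJLS]{BBFJLS} G. Bellamy, C. Bonnaf\'e, B. Fu, D. Juteau, P. Levy and E. Sommers, A new family of isolated symplectic singularities with trivial local fundamental group, Proc. London Math. Soc. 126 (2023).
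\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem[Bi]{Bi} J.-M. Bismut, The Atiyah--Singer theorems: a probabilistic approach I, J. Funct. Anal. 57 (1984).
\bibitem[BG]{BG} C. Boyer and K. Galicki, Sasakian Geometry, Oxford Univ. Press, 2008.
\bibitem[CT]{CT} J. Cheeger and G. Tian, Curvature and injectivity radius estimates for Einstein 4-manifolds, J. Amer. Math. Soc. 19 (2006).
\bibitem[EFGMS]{EFGMS} P. Engel, S. Filipazzi, F. Greer, M. Mauri and R. Svaldi, Boundedness of some fibered K-trivial varieties, arXiv:2507.00973.
\bibitem[EGZ]{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, Singular K\"ahler--Einstein metrics, J. Amer. Math. Soc. 22 (2009).
\bibitem[FM]{FM} L. Fu and G. Menet, On the Betti numbers of compact holomorphic symplectic orbifolds of dimension four, Math. Z. 299 (2021).
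\bibitem[GGK]{GGK} D. Greb, H. Guenancia and S. Kebekus, Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups, Geom. Topol. 23 (2019).
\bibitem[G]{G} D. Guan, On the Betti numbers of irreducible compact hyperk\"ahler manifolds of complex dimension four, Math. Res. Lett. 8 (2001).
\bibitem[HP]{HP} A. H\"oring and T. Peternell, Algebraic integrability of foliations with numerically trivial canonical bundle, Invent. Math. 216 (2019).
\bibitem[K]{K} D. Kaledin, Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. 600 (2006).
\bibitem[Ka]{Ka} T. Kawasaki, The Riemann--Roch theorem for complex V-manifolds, Osaka J. Math. 16 (1979).
\bibitem[KL]{KL} Y.-H. Kiem and J. Li, Localizing virtual cycles by cosections, J. Amer. Math. Soc. 26 (2013).
\bibitem[Ko]{Ko} J. Koll\'ar, Effective base point freeness, Math. Ann. 296 (1993).
\bibitem[KM]{KM} J. Koll\'ar and S. Mori, Classification of three-dimensional flips, J. Amer. Math. Soc. 5 (1992).
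\bibitem[LT]{LT} C. Li and G. Tian, Orbifold regularity of weak K\"ahler--Einstein metrics, Contemp. Math. 735 (2019).
\bibitem[LW]{LW} A. Libgober and J. Wood, Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types, J. Differential Geom. 32 (1990).
\bibitem[MQ]{MQ} V. Mathai and D. Quillen, Superconnections, Thom classes, and equivariant differential forms, Topology 25 (1986).
\bibitem[Mu]{Mu} S. Mukai, Finite groups of automorphisms of K3 surfaces and the Mathieu group, Invent. Math. 94 (1988).
\bibitem[N1]{N1} Y. Namikawa, A note on symplectic singularities, arXiv:math/0101028.
\bibitem[N2]{N2} Y. Namikawa, Flops and Poisson deformations of symplectic varieties, Publ. RIMS 44 (2008).
\bibitem[N3]{N3} Y. Namikawa, A finiteness theorem on symplectic singularities, Compos. Math. 152 (2016).
\bibitem[NO]{NO} Y. Namikawa and Y. Odaka, Canonical torus action on symplectic singularities, arXiv:2503.15791.
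\bibitem[NS]{NS} Y. Nitta and K. Sekiya, Uniqueness of Sasaki--Einstein metrics, Tohoku Math. J. 64 (2012).
\bibitem[O]{O} Y. Odaka, Symplectic singularity as hyperK\"ahler cone, arXiv:2610.35510.
\bibitem[R]{R} Z. Ran, Hodge theory and deformations of maps, Compositio Math. 97 (1995).
\bibitem[Sa]{Sa} S. Salamon, On the cohomology of K\"ahler and hyper-K\"ahler manifolds, Topology 35 (1996).
\bibitem[Sw]{Sw} A. Swann, HyperK\"ahler and quaternionic K\"ahler geometry, Math. Ann. 289 (1991).
\bibitem[XZ]{XZ} C. Xu and Z. Zhuang, Stable degeneration, non-degenerate forms, and Kaledin's conjecture, with an appendix by H. Guenancia, arXiv:2606.02401.
\bibitem[Y]{Y} R. Yamagishi, Singularities of Fano varieties of lines on singular cubic fourfolds, arXiv:1712.03546.
\bibitem[Zh]{Zh} J. Zhang, On polynomial convergence to tangent cones for singular K\"ahler--Einstein metrics, arXiv:2407.07382.
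\end{thebibliography}

\end{document}
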